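# Free boundary regularity for Poisson kernels without Ahlfors regularity

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper studies how far the Poisson kernel of a domain controls the size of its boundary, and through the size its regularity. Alt and Caffarelli [AC] showed that a flat boundary has Hölder continuous normal if the logarithm of the Poisson kernel is Hölder continuous. Kenig and Toro [KT2] proved the endpoint result, with VMO in place of Hölder continuity. Both theorems assume that the boundary is Ahlfors regular. We replace this uniform assumption by a pointwise one, which may fail on a set of almost full dimension. We also show that the admissible codimension of the exceptional set is of the best possible order.

We begin with the definitions. Let $\Omega\subset\mathbf R^{n+1}$ be a domain, $\Delta(Q,r)=B(Q,r)\cap\partial\Omega$ and $\sigma=\mathcal H^n\llcorner\partial\Omega$. We write $\vec n$ for the inner unit normal, $\dim$ for Hausdorff dimension, and $\omega_n$ for the volume of the unit ball of $\mathbf R^n$. The harmonic measure $\omega$ and the Green's function $u$ have a fixed pole, which may be at infinity if $\Omega$ is unbounded.

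*Definition* 1.1. $\Omega$ is *$\delta$-Reifenberg flat* if for each compact $K\subset\partial\Omega$ there is $R>0$ such that, for $Q\in K$ and $r\le R$, some unit vector $e=e(Q,r)$ satisfies
$$B(Q,r)\cap\{(X-Q)\cdot e>\delta r\}\subset\Omega,\qquad B(Q,r)\cap\{(X-Q)\cdot e<-\delta r\}\subset\Omega^c. \tag{1.1}$$
If $\Omega$ is unbounded we also require (1.1) for all $Q$ and $r$, with a small dimensional constant in place of $\delta$.

Up to a constant factor in $\delta$ this is the definition in [KT2]. For small $\delta$ these domains are non-tangentially accessible (NTA) in the sense of [JK]; see [KT1].

*Definition* 1.2. Let $\sigma$ be locally finite. A function $f\in L^1_{\rm loc}(\sigma)$ is in VMO if $\sigma(\Delta)^{-1}\int_\Delta|f-f_\Delta|\,d\sigma\to0$ as the radius of $\Delta$ tends to $0$, uniformly for centers in compact sets. Here $f_\Delta$ is the $\sigma$-average. The statement $\log k\in\mathrm{VMO}$ includes the existence of the Poisson kernel, that is, $d\omega=k\,d\sigma$.

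*Definition* 1.3. Let $V$ be open. $\Omega$ is *chord arc with vanishing constant in $V$* if, as $r\to0$ and uniformly for $Q$ in compact subsets of $V\cap\partial\Omega$, (1.1) holds with $\delta\to0$, $\sigma(\Delta(Q,r))/\omega_nr^n\to1$, and the mean oscillation of $\vec n$ on $\Delta(Q,r)$ tends to $0$.

For $V=\mathbf R^{n+1}$ this is the notion in [KT2, Theorem 4.6], except that we ask nothing of $\sigma$ at infinity. Recall that $\partial\Omega$ is *Ahlfors regular* if $\sigma(\Delta(Q,r))\approx r^n$ uniformly for $r<\operatorname{diam}\partial\Omega$. The measure $\omega$ is *asymptotically optimally doubling* if, for each $\tau\in(0,1)$, $\omega(\Delta(Q,\tau r))/\omega(\Delta(Q,r))\to\tau^n$ locally uniformly as $r\to0$.

THEOREM ([KT3], [KT4]). *Assume that:*

1. *$\Omega$ is $\delta$-Reifenberg flat with $\delta$ small;*
2. *$\log k\in\mathrm{VMO}$;*
3. *$\partial\Omega$ is Ahlfors regular.*

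*Then $\Omega$ is chord arc with vanishing constant.*

This was conjectured in [KT2], where it was proved when in addition $\vec n$ has small mean oscillation and $\omega$ is asymptotically optimally doubling. Azzam, Mourgoglou and Tolsa [AMT] showed that in $\mathbf R^3$ hypothesis 1 may be replaced by the NTA condition for $\Omega$ and its exterior.

Hypothesis 3 cannot simply be deleted. There are *pseudospheres*, that is, bounded domains other than balls whose Poisson kernel is constant. They were constructed by Keldysh and Lavrentiev [KL] in the plane (see also [DSS]) and by Lewis and Vogel [LV1], [LV2] in space. We measure the failure of hypothesis 3 by the set
$$S=\Big\{Q\in\partial\Omega:\ \lim_{r\to0}r^{-n}\sigma(\Delta(Q,r))=\infty\Big\},$$
which also occurs in Badger's work on absolute continuity [B]. If $\sigma$ is locally finite, then $\mathcal H^n(S)=0$ automatically.

MAIN THEOREM. *There are $\delta(n)>0$ and $C_0=C_0(n)$ with the following property. Let $V$ be open, and assume that:*

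1. *$\Omega$ is $\delta$-Reifenberg flat with $\delta\le\delta(n)$, and $\sigma$ is locally finite;*
2. *$\log k\in\mathrm{VMO}$;*
3. *$\dim(S\cap V)<n-C_0\delta^4$.*

*Then $S\cap V=\emptyset$ and $\Omega$ is chord arc with vanishing constant in $V$. If $n=1$, one may take $C_0=0$.*

No bound on the density is assumed off $S$, and $\sigma$ is not assumed to be doubling.

By [KT2, Theorem 3.4], a Reifenberg flat domain has asymptotically optimally doubling harmonic measure exactly when it is $\delta$-Reifenberg flat for every $\delta>0$. The main theorem of [KT2] therefore takes the following form.

COROLLARY 1.1. *Let $\Omega$ be $\delta(n)$-Reifenberg flat with $\sigma$ locally finite. Assume that $\omega$ is asymptotically optimally doubling and $\log k\in\mathrm{VMO}$. Then $\Omega$ is chord arc with vanishing constant if and only if $\dim S<n$.*

For $n\ge2$ both statements are sharp, the first up to the value of $C_0$.

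THEOREM 1.2. *Let $n\ge2$ and let $\delta>0$ be small. There are a bounded $\delta$-Reifenberg flat domain $\Omega$ and a compact set $K\subset\partial\Omega$ such that:*

1. *$\sigma$ is a constant multiple of $\omega$;*
2. *$\partial\Omega\setminus K$ is real analytic, but $\emptyset\ne S\subset K$ and $\vec n\notin\mathrm{VMO}$;*
3. *$\dim K\le n-c(n)\delta^4$, where $c(n)>0$.*

*Moreover, let $h$ be a gauge function with $h(r)=o(r^s)$ for every $s<n$. Then there is such a domain satisfying 1 and 2 for which $\omega$ is asymptotically optimally doubling and $\mathcal H^h(K)=0$.*

Without flatness we obtain a similar result with a smaller exceptional set, which we do not claim to be optimal.

THEOREM 1.3. *Let $\Omega$ be a bounded NTA domain with $\sigma$ finite and $\log k\in\mathrm{VMO}$. If $S$ is countable, then $\partial\Omega$ is Ahlfors regular. If moreover $n=2$ and the exterior of $\Omega$ is NTA, then $\vec n\in\mathrm{VMO}$.*

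In Section 2 we show that $u\Delta\log|\nabla u|$ is a divergence plus a term cubic in $\nabla^2u$. As a result $\log|\nabla u|$ behaves like a martingale with steps $O(\delta)$ while it stays in an interval of length $c/\delta$. Leaving such an interval typically takes at least $c\delta^{-4}$ scales, which explains the exponent. In Section 3 we use this to build a large Cantor set in $S$ whenever Ahlfors regularity fails. The construction is modelled on those of Makarov [M] and Rohde [Ro] for Bloch functions, to which the case $n=1$ is closely related. Section 4 completes the proof of the Main Theorem by a local version of the blow-up argument of [KT3]. Section 5 proves Theorem 1.3.

In Sections 6 and 7 we prove Theorem 1.2 by solving a Bernoulli problem inside a snowflake. That a cubic term of either sign governs harmonic measure on snowflakes in space was discovered by Wolff [W].

## 2. Green's function and surface measure

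In this section we approximate $u$ by linear functions, compute the Laplacian of $\log|\nabla u|$, and prove that $\sigma$ is doubling.

In Sections 2–4, $\Omega$ is $\delta$-Reifenberg flat with $\delta\le\delta(n)$, and $C,c$ depend only on $n$. All statements concern points near a fixed compact subset of $\partial\Omega$ and radii below a threshold, which may depend on all the data. Extend $u$ by zero, and put $d(X)=\operatorname{dist}(X,\partial\Omega)$ and $m(Q,r)=\sup_{B(Q,r)}u$. The estimates of [JK, §4] (see also [KT2, §3]) and (1.1) give
$$m(Q,s)\le C(s/r)^\alpha m(Q,r)\quad(s\le r),\qquad m(Q,2r)\le Cu(X)\quad(X\in\Omega\cap B(Q,r),\ d(X)\ge r/8), \tag{2.1}$$
$$\omega(\Delta(Q,r))\approx r^{n-1}m(Q,r),\qquad \omega(\Delta(Q,3r))\le C\omega(\Delta(Q,r)),\qquad\sigma(\Delta(Q,r))\ge cr^n. \tag{2.2}$$

Estimates like the next one appear in [KT1] and [LN]. We need the linear dependence on $\delta$.

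LEMMA 2.1. *With $a=m(Q,r)/r$ and $e=e(Q,r)$,*
$$|u(X)-a((X-Q)\cdot e)^+|\le C\delta ar\quad\text{in }B(Q,r). \tag{2.3}$$
*Consequently, in $\Omega$ near the boundary,*
$$u\approx d\,|\nabla u|,\qquad d\,|\nabla^2u|\le C\delta|\nabla u|,\qquad\nabla u\cdot\nabla d\ge\tfrac12|\nabla u|\ \text{ a.e.} \tag{2.4}$$
*The threshold for $r$ depends only on $n$, $\delta$, the radius $R$ in Definition 1.1, and the distance to the pole.*

*Proof.* Suppose that, for some small $\gamma\ge\delta$,
$$m(Q,4\delta r)\le\gamma\,m(Q,r)\quad\text{for all }Q\text{ and all small }r. \tag{2.5}$$
Let $E(r)=\min_{a\ge0}\sup_{B(Q,r)}|u-a((X-Q)\cdot e(Q,r))^+|/m(Q,r)\le1$. Normalize $Q=0$, $r=1$, $m(0,1)=1$, and write $t=X\cdot e$. By (2.5), $u\le C\gamma$ on $B(0,3/4)\cap\{t\le\delta\}$.

Let $g$ be harmonic in $B(\delta e,1/2)\cap\{t>\delta\}$, equal to $u$ on the curved boundary and to $0$ on the flat one. Then $0\le u-g\le C\gamma$. By (2.1) and Hopf's lemma, $g\ge c(t-\delta)$ near the center. So $m(0,\lambda)\ge c\lambda$ for $4\delta\le\lambda\le1/8$.

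For the optimal $a$, the function $g-a(t-\delta)$ is bounded by $E(1)+C\gamma$ and vanishes on $t=\delta$. By odd reflection, with $a'=\partial_tg(\delta e)$,
$$|u-a't^+|\le C\lambda^2E(1)+C\gamma\quad\text{in }B(0,\lambda).$$
Since $|e(0,\lambda)-e|\le C\delta/\lambda$, we get $E(\lambda)\le C\lambda E(1)+C\gamma/\lambda$. Fix $\lambda$ with $C\lambda\le1/2$ and iterate. For small $r$ this proves (2.3) with $\gamma$ in place of $\delta$. In particular $m(Q,r/2)\le(\frac12+C\gamma)m(Q,r)$.

By (2.1), (2.5) holds with $\gamma=C\delta^\alpha$. Iterating the last inequality gives
$$m(Q,4\delta r)\le C\delta(1+C\delta^\alpha)^{\log_2(1/\delta)}m(Q,r)\le C\delta\,m(Q,r).$$
So (2.5) holds with $\gamma=C\delta$, and (2.3) follows.

Given $X$, let $Q$ be a nearest boundary point and $r=2d(X)$. As $B(X,d(X))\subset\Omega$, (1.1) gives $(X-Q)\cdot e\ge(1-2\delta)d(X)$. Interior estimates for $u-a(X-Q)\cdot e$ now give (2.4). □

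Near the boundary define
$$v=\log|\nabla u|,\qquad\nu=\nabla u/|\nabla u|,\qquad M=(\partial_j\nu_i)_{ij},\qquad q=|\nabla^2u|^2/|\nabla u|^2.$$
Let $s_j=s_j(M)$ be the elementary symmetric functions of the eigenvalues of $M$. Put
$$Y=s_2\nu-s_1M\nu+M^2\nu,\qquad\mathcal C=3s_3-\nabla v\cdot Y.$$
Then $|\nabla v|^2\le q$, $|Y|\le Cq$ and $|\mathcal C|\le Cq^{3/2}$. By (2.4), $ue^{-v}\sqrt q\le C\delta$. For smooth $\Phi:\mathbf R\to\mathbf R$ let
$$F_\Phi=\Phi(v)\nabla u-\Phi'(v)\big(u\nabla v+u^2e^{-v}Y\big).$$

LEMMA 2.2. *We have $\Delta v=q-2|\nabla v|^2$, and*
$$-\operatorname{div}F_\Phi=\Phi''(v)\,u|\nabla v|^2+u^2e^{-v}\big(\Phi'(v)\,\mathcal C+\Phi''(v)\nabla v\cdot Y\big). \tag{2.6}$$
*The last term is bounded by $C\delta(|\Phi'|+|\Phi''|)uq$, and it vanishes if $n=1$.*

*Proof.* The first formula is a rewriting of $\Delta|\nabla u|^2=2|\nabla^2u|^2$. Since $\nabla^2u=e^v(M+\nu\otimes\nabla v)$ is symmetric and traceless, $\nabla v=M\nu-s_1\nu$. Also $\operatorname{div}(M\nu)=\operatorname{tr}M^2+\nu\cdot\nabla s_1$. Hence $\Delta v=\operatorname{tr}M^2-s_1^2=-2s_2$. Next,
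$$\begin{aligned}\operatorname{div}(s_2\nu)&=s_1s_2+s_1\,\nu\cdot\nabla s_1-\tfrac12\nu\cdot\nabla\operatorname{tr}M^2,\\ \operatorname{div}(s_1M\nu)&=M\nu\cdot\nabla s_1+s_1\operatorname{tr}M^2+s_1\,\nu\cdot\nabla s_1,\\ \operatorname{div}(M^2\nu)&=M\nu\cdot\nabla s_1+\tfrac12\nu\cdot\nabla\operatorname{tr}M^2+\operatorname{tr}M^3.\end{aligned}$$
By Newton's identity $\operatorname{div}Y=3s_3$, a classical formula (compare Reilly [Re]). Since $M^T\nu=0$, we have $Y\cdot\nu=s_2$. Therefore
$$\operatorname{div}(u^2e^{-v}Y)=2us_2+u^2e^{-v}\mathcal C=-u\Delta v+u^2e^{-v}\mathcal C.$$
Together with $\operatorname{div}(\Phi\nabla u-u\Phi'\nabla v)=-u(\Phi''|\nabla v|^2+\Phi'\Delta v)$, this gives (2.6). If $n=1$, then $s_3=0$, and $Y=0$ by the Cayley–Hamilton theorem. □

The covering argument in the next proof follows [MMNO].

LEMMA 2.3. *If $\sigma$ is locally finite and $\log k\in\mathrm{VMO}$, then $\sigma(3\Delta)\le C\sigma(\Delta)$ for small surface balls $\Delta$. Moreover, uniformly as the radius tends to $0$,*
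$$\frac1{\sigma(\Delta)}\int_\Delta|k/k_\Delta-1|^2d\sigma\to0. \tag{2.7}$$

*Proof.* Let $\varepsilon$ be a small dimensional constant. We work with radii at most $r_0$, for which $f=\log k$ has mean oscillation at most $\varepsilon$. Let $E^\rho$ denote the $\rho$-neighborhood of $E$. We claim that if $k_{\Delta(Q,\rho)}\le\lambda$ for all $Q\in E$, then
$$\sigma(E\cap\{k>e^2\lambda\})\le C\varepsilon\,\sigma(E^\rho\cap\{k>\lambda\}). \tag{2.8}$$
Only countably many spheres carry $\sigma$-mass. So for a.e. $Q$ in the set on the left, $r\mapsto f_{\Delta(Q,r)}$ is continuous. It exceeds $\log\lambda+2$ for small $r$, and is at most $\log\lambda$ at $r=\rho$ by Jensen's inequality. On a ball $\Delta$ where it equals $\log\lambda+1$,
$$\sigma(\Delta\cap\{k>e^2\lambda\})\le\varepsilon\sigma(\Delta)\le2\varepsilon\,\sigma(\Delta\cap\{k>\lambda\}).$$
Besicovitch's covering theorem gives (2.8).

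By (2.2), $k_{\Delta(Q,\rho)}\le A\rho^{-n}$ locally, for some finite $A$. Apply (2.8) successively with $\lambda_j=e^{2j}$ and $\rho_j=(A/\lambda_j)^{1/n}$, for large $j$. The $\rho_j$ are summable, so locally $\sigma\{k>e^{2j}\}=O((C\varepsilon)^j)$. Thus $k\in L^2_{\rm loc}(\sigma)$.

Now take $E=\Delta=\Delta(Q,r)$ and $\rho=2r$. Since $\omega$ is doubling, (2.8) applies to every $\lambda\ge Ck_\Delta$. Integration in $\lambda$ gives
$$\int_\Delta k^2d\sigma\le C\varepsilon\int_{3\Delta}k^2d\sigma+C\frac{\omega(\Delta)^2}{\sigma(\Delta)}.$$
Iterate $J$ times, where $3^Jr\approx r_0$. The quantity $\omega(\Delta)^2/\sigma(\Delta)$ grows by at most a factor $C$ at each step. At radius about $r_0$ it dominates $\int k^2d\sigma$ up to a finite factor $A'$ independent of $r$. Hence, for small $r$,
$$\int_\Delta k^2d\sigma\le\big(C+A'(C\varepsilon)^J\big)\frac{\omega(\Delta)^2}{\sigma(\Delta)}\le C\frac{\omega(\Delta)^2}{\sigma(\Delta)}.$$
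It follows that
$$\omega(3\Delta)^2\le C\omega(\Delta)^2\le C\sigma(\Delta)\int_{3\Delta}k^2d\sigma\le C\omega(3\Delta)^2\frac{\sigma(\Delta)}{\sigma(3\Delta)}.$$
So $\sigma$ is doubling, and (2.7) follows from the John–Nirenberg inequality. □

## 3. The set of infinite density

In this section we assume hypotheses 1 and 2 of the Main Theorem and prove the following statement.

THEOREM 3.1. *If $r^{-n}\sigma(\Delta(Q,r))$ is unbounded for $r\le1$ and $Q$ in some compact subset of $V\cap\partial\Omega$, then $\dim(S\cap V)\ge n-C_0\delta^4$. If $n=1$, then $\dim(S\cap V)=1$.*

We use dyadic cubes [Ch], in the form given in [KRS, Theorem 2.1]. These are nested Borel partitions of $\partial\Omega$. A cube $P$ of generation $j$ has $\ell(P)=4^{-j}$ and satisfies $\Delta(Q_P,\ell(P)/6)\subset P\subset\Delta(Q_P,2\ell(P))$.

Let $\mu$ be $\omega$ or $\sigma$. By doubling, every small cube $R$ has a descendant, boundedly many generations down, which carries a fixed fraction of $\mu(R)$ and lies at distance at least $c\ell(R)$ from $\partial\Omega\setminus R$. Iterating this in $P$ and its neighbors gives, for some $\beta=\beta(n)>0$,
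$$\mu\{Q:\operatorname{dist}(Q,P)+\operatorname{dist}(Q,\partial\Omega\setminus P)\le t\ell(P)\}\le Ct^\beta\mu(P),\qquad0<t\le1. \tag{3.1}$$
Put $\xi_P=\log(\sigma(P)/\ell(P)^n)$.

MAIN LEMMA. *There are dimensional constants $L_0,c_0,c_1>0$ as follows. Let $L\ge L_0$, and if $n\ge2$ let $L\le c_0/\delta$. Put $T=\lfloor c_1L^2/\delta^2\rfloor$. If $P_0$ is a small cube with $\xi_{P_0}\ge2L$, then for each sign $\pm$ there is a finite family of disjoint cubes $P\subset P_0$ such that:*

1. *$\sum\sigma(P)\ge\sigma(P_0)/4$, and each $\ell(P)\le4^{-T}\ell(P_0)$;*
2. *$\pm(\xi_P-\xi_{P_0})\ge L/2$;*
3. *$|\xi_R-\xi_{P_0}|\le2L$ for every cube $R$ between $P$ and $P_0$.*

We first derive the theorem from the lemma.

*Proof of Theorem 3.1.* Fix an admissible $L$. By hypothesis there is a small cube $P_0$ with $\overline{P_0}\subset V$ and $\xi_{P_0}\ge5L$. Let $g_i=\xi_{P_0}+\log(1+i)$ and $\mathcal G_0=\{P_0\}$. To obtain $\mathcal G_{i+1}$, apply the Main Lemma to each $P\in\mathcal G_i$, with the sign $+$ if $\xi_P\le g_i$ and the sign $-$ otherwise.

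By induction $|\xi_P-g_i|\le3L$ for $P\in\mathcal G_i$, so the construction continues indefinitely. Also $|\xi_R-g_i|\le5L$ for the cubes $R$ between $\mathcal G_i$ and $\mathcal G_{i+1}$. Since $g_i\to\infty$, each nested chain $P_0\supset P_1\supset\cdots$ with $P_i\in\mathcal G_i$ shrinks to a point of $S\cap V$.

Define a probability measure on chains by dividing the mass of each cube among its successors in proportion to $\sigma$. Let $R$ lie between $\mathcal G_i$ and $\mathcal G_{i+1}$, $j$ generations below $P_0$. Then $i\le j/T$, and the chains through $R$ have mass at most
$$4^{i+1}\sigma(R)/\sigma(P_0)\le A(1+j)\,\ell(R)^{n-1/T},$$
with $A$ independent of $R$. The mass distribution principle gives $\dim(S\cap V)\ge n-1/T$. If $n\ge2$, take $L=c_0/\delta$. If $n=1$, let $L\to\infty$. □

To prove the Main Lemma we integrate (2.6) over stopping time regions. Let $\eta$ be the continuous function equal to $1$ on $[0,2]$, to $0$ on $[3,\infty)$, and affine in between. For $X\in\Omega$ set
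$$\pi_P(X)=\frac{\int_P\eta(|X-Q|/d(X))\,d\omega(Q)}{\int_{\partial\Omega}\eta(|X-Q|/d(X))\,d\omega(Q)},\qquad\chi_P=\eta(d/\ell(P))\,\pi_P.$$
By doubling, $|\nabla\chi_P|\le C/d$. Since $\pi_P$ is additive in $P$, the function $\chi_P-\sum_{P'\text{ child of }P}\chi_{P'}$ lies between $0$ and $1$ and is supported in
$$W_P=\{X\in\Omega:\ \ell(P)/2\le d(X)\le3\ell(P),\ \operatorname{dist}(X,P)\le9\ell(P)\}.$$
Let $v_P$ be the value of $v$ at a point of $W_P$. By (2.2), (2.4) and Harnack chains,
$$v_P=\log\frac{\omega(P)}{\ell(P)^n}+O(1),\qquad|v-v_P|\le C\delta\ \text{ on }W_P,\qquad\int_{W_P}uq\le C\delta^2\omega(P). \tag{3.2}$$
Likewise $|v_{P'}-v_P|\le C\delta$ for each child $P'$.

LEMMA 3.2. *Let $v_0\in\mathbf R$, and let $\Phi(s)$ be $s-v_0$ or $(s-v_0)^2$. Then*
$$-\int_\Omega F_\Phi\cdot\nabla\chi_P=\omega(P)\Big(\Phi(v_P)+O\big(\delta(1+|\Phi'(v_P)|)\big)\Big).$$
*The same holds if the term containing $Y$ is omitted from $F_\Phi$.*

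*Proof.* Consider the layer where $d\approx4^{-i}\ell(P)$, $i\ge0$. Except in the top layer, $\nabla\chi_P$ is supported within $3d$ of both $P$ and $\partial\Omega\setminus P$. Cover the support by Whitney balls. By (2.2), (2.4) and (3.1), the integral of $|\nabla u||\nabla\chi_P|$ over the layer is at most $C4^{-i\beta}\omega(P)$. On this support $|v-v_P|\le C\delta(1+i)$, and so
$$|F_\Phi-\Phi(v_P)\nabla u|\le C\delta(1+i)^2(1+|\Phi'(v_P)|)\,|\nabla u|.$$
After summing in $i$, it remains to show that $-\int\nabla u\cdot\nabla\chi_P=\omega(P)$.

Let $b=\operatorname{dist}(\cdot,P)+\operatorname{dist}(\cdot,\partial\Omega\setminus P)$ and $\zeta_t=1-\eta(b/t)$. Where $\zeta_t\ne0$ and $d<t/3$, the function $\pi_P$ is $0$ or $1$. So $\zeta_t\chi_P$ is Lipschitz on $\overline\Omega$ with boundary values $\zeta_t1_P$, and
$$-\int\nabla u\cdot\nabla(\zeta_t\chi_P)=\int_P\zeta_t\,d\omega.$$
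Caccioppoli's inequality gives $\int_{B(Q,t)}|\nabla u|\le Ct\,\omega(\Delta(Q,t))$. By (3.1), as $t\to0$ we therefore have $\int\chi_P|\nabla u||\nabla\zeta_t|\to0$, while the right side tends to $\omega(P)$. □

*Proof of the Main Lemma.* Let $v_0=v_{P_0}$. Let $\mathbb P$ and $\mathbb E$ denote probability and expectation for $\omega/\omega(P_0)$ on $P_0$. For $N\ge1$, let $\mathcal F_N$ consist of the maximal cubes $P\subset P_0$ which satisfy $|v_P-v_0|\ge L$ or lie $N$ generations below $P_0$. Put $Z_N=v_P-v_0$ on $P\in\mathcal F_N$. Then $|Z_N|\le L+1$.

*Step 1: the first two moments.* The function $\chi=\chi_{P_0}-\sum_{P\in\mathcal F_N}\chi_P$ is nonnegative. It is supported in the union of the sets $W_R$, where $R\subset P_0$ runs over the strict ancestors of cubes of $\mathcal F_N$. Hence $|v-v_0|\le L+1$ on its support. Set
$$\mathcal E=\frac1{\omega(P_0)}\int\chi uq,\qquad\mathcal D=\frac1{\omega(P_0)}\int\chi u|\nabla v|^2.$$
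By (3.2), $\mathcal E\le C\delta^2N$. We use $-\int\chi\operatorname{div}F=\int F\cdot\nabla\chi$ for three fields: $F_\Phi$ with $\Phi=s-v_0$, the field $(v-v_0)\nabla u-u\nabla v$, and $F_\Phi$ with $\Phi=(s-v_0)^2$. Lemmas 2.2 and 3.2 give, respectively,
$$\mathbb EZ_N=O(\delta\mathcal E+\delta),\qquad\mathbb EZ_N=\mathcal E-2\mathcal D+O(\delta),\qquad\mathbb EZ_N^2=2\mathcal D+O(\delta L\mathcal E+\delta L).$$
If $n=1$, the errors containing $\mathcal E$ are absent. In either case, for small $c_0$,
$$|\mathbb EZ_N^2-\mathcal E|\le\mathcal E/2+C\delta L.$$
Thus $\mathcal E\le CL^2$ and $\mathbb EZ_N^2\le C(\delta^2N+\delta L)$. For small $c_0$, $c_1$ and $\delta$ we conclude that
$$|\mathbb EZ_N|\le L/100\ \text{ for all }N,\qquad\mathbb P(|Z_T|\ge L)\le1/10. \tag{3.3}$$

*Step 2: most points stop.* Let $a_P=\log(\omega(P)/\sigma(P))$, so that $\xi_P=v_P-a_P+O(1)$. Let $\kappa=e^{a_{P_0}}$ and $\varepsilon=1/100$. By Lemma 2.3, if $P_0$ is small then
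$$\int_{P_0}|k/\kappa-1|\,d\sigma\le\varepsilon\sigma(P_0).$$
So $\mathbb P$ and $\sigma/\sigma(P_0)$ differ by at most $\varepsilon$ on every subset of $P_0$.

Call $P\subset P_0$ *bad* if $|a_P-a_{P_0}|>1$. For such a cube $\int_P|k/\kappa-1|\,d\sigma\ge\sigma(P)/2$. Hence the union of the bad cubes has probability at most $3\varepsilon$.

The upper density of $\sigma$ is at most $1$ almost everywhere. So at almost every point outside the bad cubes, all sufficiently small cubes $P$ containing the point satisfy
$$v_P-v_0=\xi_P-\xi_{P_0}+O(1)\le C-2L\le-L.$$
We may therefore fix $N>T$ with $\mathbb P(|Z_N|\ge L)\ge1-4\varepsilon$.

*Step 3: selection.* Put $p_\pm=\mathbb P(\pm Z_N\ge L)$. Then $|\mathbb EZ_N-L(p_+-p_-)|\le1+4\varepsilon L$. With (3.3) and $L_0\ge100$, this gives $p_\pm\ge0.45$.

From the cubes of $\mathcal F_N$ on which $\pm Z_N\ge L$, discard those at most $T$ generations below $P_0$ and those contained in a bad cube. The remaining ones have $\sigma$-proportion at least $0.45-0.1-4\varepsilon>1/4$. For them and their ancestors $R\subset P_0$ we have $\xi_R-\xi_{P_0}=v_R-v_0+O(1)$. This proves 2 and 3 if $L_0$ is large. □

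## 4. Rellich's identity and blow-ups

We now finish the proof of the Main Theorem. By Theorem 3.1, on each compact subset of $V$ we have $\sigma(\Delta(Q,r))\le Ar^n$ for some $A$. If $\Omega$ is bounded and $V=\mathbf R^{n+1}$, the theorem of [KT3] applies directly. In general we localize its proof, using the following rigidity result.

THEOREM ([KT4]). *Let $\Omega$ be an unbounded domain with Ahlfors regular boundary which satisfies (1.1) at all points and scales with $\delta\le\delta(n)$. If the Green's function and Poisson kernel with pole at infinity satisfy $|\nabla u|\le1$ and $k\ge1$, then $\Omega$ is a half space.*

*Proof of the Main Theorem.* Let $Q\in V$ be a point of the reduced boundary and a Lebesgue point of $k$. Any limit of $u(Q+rX)/r$ as $r\to0$ vanishes on $\{X\cdot\vec n(Q)<0\}$ and has the same Laplacian as $k(Q)(X\cdot\vec n(Q))^+$. So it equals that function. Hence $\nabla u\to k\vec n$ nontangentially, almost everywhere in $V$. By (2.2) and (2.4), the truncated nontangential maximal function of $\nabla u$ is locally bounded by a multiple of the Hardy–Littlewood maximal function of $k$. It is therefore in $L^2_{\rm loc}(\sigma)$.

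The tensor $\mathbf T=|\nabla u|^2I-2\nabla u\otimes\nabla u$ is divergence free. Test it against $(1-\eta(d/t))\,\Xi$, where $\Xi$ is a smooth field compactly supported in $V$ away from the pole. As $t\to0$, the measures $\nabla(1-\eta(d/t))\,dX$ on $\Omega$ converge weakly to $\vec n\,d\sigma$. The integral of a function against their total variation is controlled by the $\sigma$-integral of its nontangential maximal function truncated at height $3t$. Dominated convergence gives Rellich's identity
$$\int_\Omega\mathbf T:D\Xi=\int k^2\,\Xi\cdot\vec n\,d\sigma. \tag{4.1}$$

Let $Q_j$ lie in a compact subset of $V\cap\partial\Omega$ and let $r_j\to0$. Put
$$\Omega_j=(\Omega-Q_j)/r_j,\qquad u_j(X)=\frac{u(Q_j+r_jX)}{r_j\,k_{\Delta(Q_j,r_j)}},$$
with corresponding $\sigma_j,\omega_j,k_j$. By (2.1) and (2.2), a subsequence converges locally uniformly to a Green's function $u_\infty$ with pole at infinity. Its domain $\Omega_\infty$ satisfies (1.1) at all points and scales. The boundaries converge locally in Hausdorff distance, $1_{\Omega_j}\to1_{\Omega_\infty}$ in $L^1_{\rm loc}$, and $\omega_j\rightharpoonup\omega_\infty$.

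By Lemma 2.3, $\int_B|k_j-1|^2d\sigma_j\to0$ for every ball $B$. Hence $\sigma_j\rightharpoonup\omega_\infty$ and $\omega_\infty(\Delta(Q,r))\le Ar^n$. Lower semicontinuity of perimeter gives $\sigma_\infty\le\omega_\infty$. Thus $\partial\Omega_\infty$ is Ahlfors regular, $k_\infty$ and $\nabla u_\infty$ are bounded, and (4.1) holds in $\Omega_\infty$.

The identity $2\int\zeta|\nabla u_j|^2=\int u_j^2\Delta\zeta$ shows that $\nabla u_j\to\nabla u_\infty$ in $L^2_{\rm loc}$. Also $\vec n_j\sigma_j\rightharpoonup\vec n_\infty\sigma_\infty$. Passing to the limit in (4.1) we find $k_\infty=1$. The bounded harmonic field $\nabla u_\infty$ is the Poisson integral of its nontangential limits, so $|\nabla u_\infty|\le1$. By [KT4], $\Omega_\infty$ is a half space, say with normal $e$.

Therefore $\sigma_j(B(0,1))\to\omega_n$, and
$$\int_{B(0,1)}|\vec n_j-e|^2d\sigma_j=2\int_{B(0,1)}(1-\vec n_j\cdot e)\,d\sigma_j\to0.$$
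Since the sequence $(Q_j,r_j)$ was arbitrary, the theorem follows. □

## 5. Domains which are not flat

Here subharmonicity of $|\nabla u|$ replaces Lemma 2.2. Constants may depend on the NTA constants. The estimates (2.1), (2.2), (3.1) and Lemma 2.3 do not require flatness.

*Proof of Theorem 1.3.* The last assertion follows from the first and the theorem of [AMT] recalled in Section 1. For the first, we prove the following claim for large $L$.

*Every small cube $P_0$ with $\xi_0=\xi_{P_0}\ge2L$ has a descendant $P$ with $\xi_P\ge\xi_0+1$, such that $\xi_R>\xi_0-L$ for all $R$ between $P$ and $P_0$.*

By doubling, each small cube has two descendants with disjoint closures, boundedly many generations down, in which $\xi$ has dropped by at most $C$. If Ahlfors regularity fails, we alternate this splitting with repeated uses of the claim. This produces a Cantor set in $S$, so $S$ is uncountable.

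Suppose the claim fails for $P_0$. Multiply $u$ and $\omega$ by a constant so that $\omega(P_0)=\sigma(P_0)$. Let $\mathcal F$ be the family of maximal cubes in $P_0$ with $\xi\le\xi_0-L$. They cover almost all of $P_0$. Let $\mathcal T$ be the family of subcubes of $P_0$ contained in no member of $\mathcal F$. Then $\xi<\xi_0+1$ on $\mathcal T$. For $\varepsilon>0$ put
$$A=(P_0\cap\{k>2\})\cup\bigcup_{P\in\mathcal F}\{Q\in P:\operatorname{dist}(Q,\partial\Omega\setminus P)\le\varepsilon\ell(P)\},\qquad H(X)=\int_Ak\,d\omega^X.$$
By (2.7) and (3.1), $\omega(P_0)^{-1}\int_Ak\,d\omega$ is as small as we wish if $\varepsilon$ and $\ell(P_0)$ are small, independently of $L$.

Let $B=B(Q_{P_0},\ell(P_0)/24)$. For $X\in\Omega\cap B$ choose a cube $P_X\subset P_0$ containing a nearest boundary point, with $d(X)\le\ell(P_X)<4d(X)$. By (2.2) and the Cauchy–Schwarz inequality,
$$|\nabla u(X)|\le Ce^{\xi_{P_X}}\frac{\omega(P_X)}{\sigma(P_X)}\le\frac{Ce^{\xi_{P_X}}}{\omega(P_X)}\int_{P_X}k\,d\omega.$$
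On $P_X$ we have $\omega^X\approx\omega/\omega(P_X)$ by [JK, Lemma 4.11]. So on $U=\{X\in\Omega\cap B:P_X\in\mathcal T\}$ we get $|\nabla u|\le Ce^{\xi_0}(1+H)$.

A point of $\partial U\cap\Omega\cap B$ is a limit of points $X'\in U$ and of points $X''$ with $P_{X''}\subset P\in\mathcal F$. The cubes $P_{X'}$ and $P_{X''}$ are near each other and of comparable size. If $\ell(P_{X''})\ge c\varepsilon\ell(P)$, then $e^{\xi_{P_{X''}}}\le C_\varepsilon e^{\xi_0-L}\le\varepsilon e^{\xi_0}$ for large $L$. Otherwise $P_{X'}$ is disjoint from $P$, so $P_{X''}\subset A$. In both cases $|\nabla u|\le Ce^{\xi_0}(\varepsilon+H)$ at the point in question.

Thus $g=1_U\big(e^{-\xi_0}|\nabla u|-C(\varepsilon+H)\big)^+$ is subharmonic in $\Omega\cap B$ and bounded by $C$. It vanishes near almost every point of $\partial\Omega\cap B$. The maximum principle and boundary Hölder continuity give $g\le C(d/\ell(P_0))^\alpha$ in $\frac12B$.

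Join a corkscrew point of $\frac18B$ to a nearest boundary point. On this segment $u\ge ce^{\xi_0}d$ by Harnack's inequality in a ball. By (2.1), for each small $s$ the segment contains a point $X$ with $d(X)\approx s\ell(P_0)$ and $|\nabla u(X)|\ge ce^{\xi_0}$. Fix $s$ small. Then take $\varepsilon$ and $\ell(P_0)$ so small that $\varepsilon+H(X)\le s^\alpha$. Finally take $L$ so large that $X\in U$. We obtain $c\le Cs^\alpha$, a contradiction. □

## 6. A snowflake

From now on $n\ge2$. In this section we build a variant $D$ of Wolff's snowflake [W] whose Green's function has linear growth only on a small set.

Fix a nonzero radial $\varphi\in C_c^\infty(\{x\in\mathbf R^n:|x|<1/2\})$ with $\hat\varphi\ge0$, for example a convolution square. Fix $\zeta\in C_c^\infty(-1/2,1/2)$ equal to $1$ near $0$. The constants $\Lambda\ge2$ and $\rho\le1/100$ will depend only on $n$. Let $\delta_0$ be small, let $\delta_{j-1}/2\le\delta_j\le\delta_{j-1}$, and put $r_j=\delta_0\rho^j$.

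Let $D_0=B(0,1)$. Given $D_{j-1}$, choose a maximal $\Lambda r_j$-separated set $\{Q_i\}\subset\partial D_{j-1}$. At $Q_i$ use coordinates $(x,t)$, with $t$ along the inner normal $e_i$. Let
$$\Theta_j(X)=X-\delta_jr_j\,\varphi(x/r_j)\,\zeta(t/r_j)\,e_i\quad\text{in }B(Q_i,r_j),$$
let $\Theta_j$ be the identity elsewhere, and set $D_j=\Theta_j(D_{j-1})$.

We have $|\nabla^l(\Theta_j-\mathrm{id})|\le C\delta_jr_j^{1-l}$ for $l\le2$. So the maximal curvatures of the $\partial D_j$ satisfy $\kappa_j\le2\kappa_{j-1}+C\delta_j/r_j$. By induction, in balls of radius $10r_j$ centered on $\partial D_j$, the domain $D_j$ is the region above a graph with Hessian at most $C\delta_j/r_j$.

The signed distance functions $d_j$, positive in $D_j$, satisfy $|d_j-d_{j-1}|\le C\delta_jr_j$. Define $D=\{\lim d_j>0\}$. It is the increasing union of the connected sets $\{d_j>C\delta_jr_{j+1}\}$. Comparing $D$ with $D_j$ at scales between $r_{j+1}$ and $5r_j$, we find that
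$$D\text{ satisfies (1.1) with constant }C\delta_j\text{ for }r\le5r_j,\qquad B(0,1-C\delta_0^2)\subset D\subset B(0,1+C\delta_0^2). \tag{6.1}$$
Here $C$ is independent of $\Lambda$ and $\rho$.

In this section $u,\omega,m,d$ refer to $D$, with pole at $0$. For a fixed $c_*=c_*(n)>0$ let
$$K_*=\{Q\in\partial D:\ m(Q,r)\ge c_*r\text{ for all }r\le\delta_0\}.$$

PROPOSITION 6.1. *If $\delta_j=\delta$ for all $j$, then $\dim K_*\le n-c\delta^4$. Given $h$ as in Theorem 1.2, one can instead choose $\delta_j\to0$ so that $\mathcal H^h(K_*)=0$. In both cases $\mathcal H^n(K_*)=\omega(K_*)=0$.*

We first linearize $\mathcal C$. If $u=t+\delta\Psi$, write $A=\nabla_x^2\Psi$ and $b=\nabla_x\Psi_t$. To leading order, $\nabla v=\delta(b,\Psi_{tt})$ and $Y=\delta^2(Ab-s_1(A)b,\ s_2(A))$. So $\delta^{-3}\mathcal C$ tends to the cubic form
$$\mathcal C_0(\nabla^2\Psi)=3s_3(A)+b\cdot(s_1(A)I-A)b-\Psi_{tt}\,s_2(A).$$
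Let $\psi$ be the Poisson extension of $\varphi$ to $\{t>0\}$. It satisfies $|\nabla^2\psi|\le C(1+|X|)^{-n-2}$.

LEMMA 6.2. *$J=\iint_{t>0}t^2\,\mathcal C_0(\nabla^2\psi)\,dx\,dt$ is negative.*

*Proof.* The term $s_3(A)$ is a divergence in $x$. The matrix $s_1(A)I-A$ is divergence free, so
$$\int b\cdot(s_1(A)I-A)b\,dx=-\int\psi_t\,\partial_ts_2(A)\,dx.$$
Hence $\int\mathcal C_0\,dx=-\partial_t\int\psi_ts_2(A)\,dx$, and $J=2\iint t\,\psi_ts_2(A)$. In Fourier variables, with $y_3=-y_1-y_2$,
$$J=-c\iint\frac{|y_3|\big(|y_1|^2|y_2|^2-(y_1\cdot y_2)^2\big)}{(|y_1|+|y_2|+|y_3|)^2}\,\hat\varphi(y_1)\hat\varphi(y_2)\hat\varphi(y_3)\,dy_1dy_2.$$
This is negative because $n\ge2$ and $\hat\varphi>0$ almost everywhere. □

Call $j$ *settled* if $j\ge N$ and $\delta_{j-N}=\delta_j$. Here $N=N(\delta_j)$ is so large that Lemma 2.1 then holds, with constant $C\delta_j$, at all radii up to $r_j/\delta_j$. Let $V_i$ be the Voronoi cells in $\mathbf R^{n+1}$ of the points $Q_i$ of stage $j$. Put
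$$a_i=m(Q_i,r_j)/r_j,\qquad t_j=\rho^{1/2}r_j,\qquad\vartheta_j=\eta(d/t_{j-1})-\eta(d/t_j).$$

LEMMA 6.3. *For suitable $\Lambda$ and $\rho$, all small $\delta_0$, all settled $j$, and all $p\in[0,1]$,*
$$\int_{D\cap V_i}\vartheta_j\,e^{(p-1)v}u^2\,\mathcal C\le\frac J4\,\delta_j^3\,a_i^{1+p}r_j^n.$$

*Proof.* Normalize $Q_i=0$, $r_j=1$, $a_i=1$, and write $\delta=\delta_j$. With $\Lambda,\rho$ fixed, consider any sequence of such configurations with $\delta\to0$. It suffices to show that, along a subsequence, $\delta^{-3}$ times the integral has a limit which is at most $J/2$.

Along a subsequence the points of stage $j$ converge to a $\Lambda$-separated, $\Lambda$-dense set $\{x_l\}\subset\mathbf R^n$, with $x_0=0$. The cell converges to $V_0\times\mathbf R$, where $B(0,\Lambda/2)\subset V_0\subset\overline B(0,\Lambda)$.

The vectors $ae$ in (2.3) change by at most $C\delta a$ between neighboring balls of comparable radii. So a subsequence of $(u-t)/\delta$ converges locally smoothly in $\{t>0\}$ to a harmonic function $\Psi$ with
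$$|\Psi(X)|\le C(1+|X|)\log(2+|X|).$$
For the same reason, for $Q'\in\partial D\cap B(0,R)$, fixed $s<1$ and small $\delta$,
$$|u-(t-t(Q'))|\le C_R\,\delta s\log(2/s)\quad\text{in }D\cap B(Q',s).$$
Thus $\Psi$ is continuous up to $t=0$, and its boundary values are the limits of $-t(Q')/\delta$.

Now $\partial D_{j-1}$ has curvature at most $C\delta\rho$, and the stages after $j$ move points by at most $C\delta\rho$. Therefore $E=\Psi-\sum_l\psi(\cdot-x_l)$ satisfies
$$|E(y,0)|\le C\rho(1+|y|^2)\quad\text{for }|y|\le1/\rho.$$
It also has the same growth bound as $\Psi$. The constants in these two bounds are independent of $\Lambda$ and $\rho$.

Since the growth is subquadratic, reflection and Liouville's theorem show that $\nabla^2E$ is the integral of $E(\cdot,0)$ against the Hessian of the Poisson kernel. That Hessian is $O(|X-y|^{-n-2})$. On the set $U=V_0\times[2\rho^{1/2},3\rho^{-1/2}]$ we obtain, for small $\rho$,
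$$|\nabla^2E|\le C_\Lambda\,\rho\big(t^{-2}+\log(1/\rho)\big),\qquad\sum_{l\ne0}|\nabla^2\psi(\cdot-x_l)|\le C\Lambda^{-n}(\Lambda+t)^{-2}.$$
Consequently
$$\int_Ut^2|\nabla^2\Psi-\nabla^2\psi|^3\le C\Lambda^{-2n-3}+C_\Lambda\,\rho^{3/2}\log^3(1/\rho).$$
The limit we seek is $\int_U\vartheta(t)\,t^2\mathcal C_0(\nabla^2\Psi)$, where $0\le\vartheta\le1$ and $\vartheta=1$ on $[3\rho^{1/2},2\rho^{-1/2}]$. By Hölder's inequality it is as close to $J$ as we wish, provided that first $\Lambda$ is large and then $\rho$ is small. □

*Proof of Proposition 6.1.* Consider a run of settled indices with $\delta_j=\delta$. Let $\Phi(s)=e^{ps}$ with $p=c_2\delta$, and put
$$I_j=-\int_DF_\Phi\cdot\nabla\eta(d/t_j),\qquad A_j=\sum_ia_i^{1+p}r_j^n.$$
By (2.4), $F_\Phi\cdot\nabla d\approx e^{(1+p)v}$. Also $e^v\approx a_i$ on $V_i\cap\operatorname{spt}\vartheta_j$. Hence $I_j\approx A_j$. By (2.6) and Lemma 6.3, if $c_2$ is small,
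$$I_j-I_{j-1}=-\int\vartheta_j\operatorname{div}F_\Phi\le\big(Cp^2\delta^2-cp\delta^3\big)A_j\le-c\delta^4I_j.$$
So along the run
$$A_j\le A'r_j^{c\delta^4}. \tag{6.2}$$
The crude bound $A_j\le Cr_j^{-3}$ shows that $A'$ depends only on where the run begins. It does not depend on the length of the run or on later choices.

Each point of $K_*$ is within $2\Lambda r_j$ of some $Q_i$ with $a_i\ge c$. Hence $K_*$ is covered by at most $CA_jr_j^{-n}$ balls of radius $2\Lambda r_j$, and $\omega(K_*)\le CA_j$ by (2.2). With (6.2), this settles the case of constant $\delta_j$.

Given $h$, let $\delta_j$ take the values $2^{-l}\delta_0$ on successive runs. By (6.2) and the hypothesis on $h$, the $l$-th run can be made so long that $A_j(1+r_j^{-n}h(4\Lambda r_j))\le2^{-l}$ at its last index, whatever the later choices. This gives the remaining assertions. □

## 7. Flat pseudospheres

We now solve the Alt–Caffarelli problem with $D$ as an obstacle. The free boundary will touch $\partial D$ only inside $K_*$. The main task is to show that it is as flat as $\partial D$.

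Let $f\ge0$ be smooth, radial and supported in $B(0,1/4)$, with $\int f=\mu_0:=2\mathcal H^n(\partial B(0,1))$. By the direct method there is a minimizer $w\ge0$ in $H_0^1(D)$ of
$$\mathcal J(w)=\int(|\nabla w|^2-2fw)+\big|\{w>0\}\setminus B(0,1/2)\big|.$$
In $B(0,1/2)$ we have $-\Delta w=f$, and so $w>0$ there. Downward variations give $-\Delta w\le f$ in $D$. Hence $w\le\mu_0G_D$ outside $B(0,1/4)$, where $G_D$ is the Green's function of $D$ with pole at $0$.

LEMMA 7.1. *Let $-\Delta g=f$ in an open set $U$.*

1. *If $\{g>w\}\Subset U\cap D$ and $|\nabla g|>1$ on $\{g>w=0\}$, then $g\le w$ in $U$.*
2. *If $U\cap B(0,1/2)=\emptyset$, $\{w>g^+\}\Subset U$, and $|\nabla g|<1$ on $\{g\le0<w\}$, then $w\le g^+$ in $U$.*

*Proof.* In case 1 let $z=(g-w)^+$ and $A=\{g>w=0\}$. The equation for $g$ gives
$$0\le\mathcal J(w+z)-\mathcal J(w)\le-\int|\nabla z|^2+|A|.$$
As $\nabla z=\nabla g$ a.e. on $A$, this forces $z=0$.

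In case 2 let $z=(w-g^+)^+$ and $A=\{g\le0<w\}$. Using $\int\nabla g\cdot\nabla z=0$,
$$0\ge\mathcal J(w)-\mathcal J(w-z)=\int_{\{g>0\}}|\nabla z|^2+\int_A\big(|\nabla z-\nabla g|^2+1-|\nabla g|^2\big).$$
Again $z=0$. □

Let $g_R$ be the radial solution of $-\Delta g=f$ which vanishes on $|X|=R$. Then $|\nabla g_R|=2|X|^{-n}$ for $|X|>1/4$. By Lemma 7.1(1) and (6.1),
$$g^+_{1-C\delta_0^2}\le w\le g^+_{1+C\delta_0^2}. \tag{7.1}$$
In particular $-\Delta w=f$ in $B(0,3/4)$. In $D\setminus\overline B(0,1/2)$ the function $w$ is a local minimizer in the sense of [AC], so it is continuous there and harmonic where positive. It tends to $0$ at $\partial D$. Thus $\Omega=\{w>0\}$ is open. It is connected by the maximum principle, and $w=\mu_0G_\Omega$ outside $B(0,1/4)$.

For $Q\in\partial\Omega$, call $w$ *$\varepsilon$-flat in $B(Q,r)$* if, for some $a\ge1$ and some unit vector $e$,
$$a((X-Q)\cdot e-\varepsilon r)^+\le w\le a((X-Q)\cdot e+\varepsilon r)^+\quad\text{in }B(Q,r).$$
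The next lemma uses De Silva's linearization [DeS]. The linearized problem is the Signorini problem, as Chang-Lara and Savin [CS] found for smooth obstacles.

LEMMA 7.2. *There are dimensional constants $\theta,\varepsilon_0>0$ as follows. Let $Q\in\partial\Omega$, $r\le\delta_0$ and $\varepsilon\le\varepsilon_0$. If $w$ is $\varepsilon$-flat in $B(Q,r)$, and $D$ satisfies (1.1) at radius $2r$ with constant $\varepsilon_0\varepsilon$, then $w$ is $\varepsilon/2$-flat in $B(Q,\theta r)$.*

*Proof.* With $\theta$ to be chosen, take a sequence of counterexamples with $\varepsilon_0\to0$. Write $B_R=B(0,R)$ and $t=X\cdot e$. Rescale so that $Q=0$ and $r=4$, and rename $4\varepsilon$ as $\varepsilon$. Then
$$a(t-\varepsilon)^+\le w\le a(t+\varepsilon)^+\quad\text{in }B_4.$$

*Step 1: the limit problem.* Along a subsequence, $(1-1/a)/\varepsilon\to\gamma\in[0,\infty]$, and $(w/a-t)/\varepsilon$ converges locally uniformly in $B_4\cap\{t>0\}$ to a harmonic function $H$ with $|H|\le1$.

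There is also an affine function $\ell(x)$, with coefficients bounded by $C$, such that in $B_2$
$$t>-\varepsilon\ell(x)+o(\varepsilon)\ \Rightarrow\ X\in D,\qquad t<-\varepsilon\ell(x)-o(\varepsilon)\ \Rightarrow\ w(X)=0. \tag{7.2}$$
If $\partial D$ misses $B_2\cap\{t>-3\varepsilon\}$, take $\ell=2$. Otherwise apply (1.1) at a point of this intersection. Since $B_4\cap\{t>\varepsilon\}\subset D$, the normal given by (1.1) is within $C\varepsilon$ of $e$, and (7.2) follows along a subsequence. Let $C_1\ge1$ be a dimensional bound for $|\ell|$ in $B_2$.

Let $b>0$ be the Newtonian potential of surface measure on the edge $\partial B_1\cap\{t=0\}$. It is even in $t$, harmonic off the edge, and tends to $+\infty$ at the edge. Fix a small $\kappa>0$. On the upper unit hemisphere choose smooth data, bounded by $C_1$, which equal $H$ where $\kappa b\le3C_1$ and equal $\ell$ near the edge. Let $z$ be the harmonic function in $B_1^+$ with these data which satisfies, on $t=0$,
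$$z\le\ell,\qquad z_t\ge-\gamma,\qquad(\ell-z)(z_t+\gamma)=0.$$
For finite $\gamma$ it is the minimizer of $\int|\nabla z|^2-2\gamma\int_{t=0}z$ under the constraint $z\le\ell$ on $t=0$. For $\gamma=\infty$ the condition means $z=\ell$ on $t=0$. In either case $|z|\le C_1$.

The function $\ell-z-\gamma t$ solves the Signorini problem with zero obstacle. By [C], $z$ is locally $C^{1,\alpha}$ up to $t=0$, with bounds depending on $\gamma$. In fact
$$\|z\|_{C^{1,\alpha}(B_{1/4}^+)}\le C\quad\text{independently of }\gamma\text{ and }\kappa. \tag{7.3}$$
Indeed, if $\gamma>8(n+1)C_1$ and $|x_0|\le1/2$, then $\ell-8C_1(|x-x_0|^2-nt^2+(n+1)t)$ is a lower barrier for $z$. So in this case $z=\ell$ on $B_{1/2}\cap\{t=0\}$.

*Step 2: comparison.* For small $\tau>0$ let $z_\tau(X)=z((1-3\tau)X+\tau e)$. This function is harmonic near the closure of $U=B_1\cap\{t>-\tau/2\}$. Put
$$Z_\pm=z_\tau\pm\kappa(b+2-t),\qquad g_\pm=a(t+\varepsilon Z_\pm).$$
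Fix $\tau$ so small that $|z_\tau-z|<\kappa/4$ on $\overline{B_1^+}\cap\{\kappa b\le3C_1\}$, and $|\partial_tz_\tau-z_t|<\kappa/4$ on the flat part of this set. We claim that far along the sequence
$$g_-\le w\le g_+^+\quad\text{in }U. \tag{7.4}$$

Where $\kappa b>2C_1$ we have $\pm Z_\pm>1$, and (7.4) follows from flatness. It also holds where $t\le-C_1\varepsilon$. Near the rest of $\partial U$ it holds because $z=H$ on that part of the hemisphere. So the sets where (7.4) fails are compactly contained in $U$, and $\nabla Z_\pm$ is bounded on them uniformly along the sequence.

At a point of $\{g_->w\}$ with $t\le2\varepsilon$, we have $t>-\varepsilon Z_-\ge-\varepsilon(\ell-\kappa/2)$. By (7.2), $\{g_->w\}\Subset D$. On $\{g_->w=0\}$ we have $|t|\le C_1\varepsilon$. Since $b_t=0$ on $t=0$, for finite $\gamma$ we get $\partial_tZ_-\ge-\gamma+\kappa/2$ there. For $\gamma=\infty$ we only need that $\partial_tZ_-$ is bounded. In both cases $|\nabla g_-|\ge a(1+\varepsilon\partial_tZ_-)>1$, and Lemma 7.1(1) applies.

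On $\{g_+\le0<w\}$ we have $|t|\le C_1\varepsilon$, and (7.2) gives $Z_+\le\ell+o(1)$. Hence $z(x,0)<\ell(x)$. So either this set is empty, or $\gamma<\infty$ and $\partial_tZ_+\le-\gamma-\kappa/2$ on it. In the latter case $|\nabla g_+|\le a(1+\varepsilon\partial_tZ_++O(\varepsilon^2))<1$. Lemma 7.1(2) completes the proof of (7.4).

*Step 3: conclusion.* Since $0\in\partial\Omega$, (7.4) gives $|z(0)|\le C\kappa$. Define $a'e'=a(e+\varepsilon\nabla z(0))$ with $|e'|=1$. Then $a'\ge1-o(\varepsilon)$, because $z_t(0)\ge-\gamma$. Replace $a'$ by $\max(a',1)$. By (7.3) and (7.4), in $B_{4\theta}$ the function $w$ lies between
$$a'\big(X\cdot e'\mp C\varepsilon(\theta^{1+\alpha}+\kappa)\big)^+.$$
Choose $\theta$, and then $\kappa$, so that $C(\theta^{1+\alpha}+\kappa)\le\theta/2$. This contradicts the choice of the sequence. □

*Proof of Theorem 1.2.* By (7.1), $w$ is $C\delta_0$-flat in $B(Q,\delta_0)$ for every $Q\in\partial\Omega$, with $a=2$. By (6.1) and repeated use of Lemma 7.2, it is $C\delta_0$-flat in all smaller balls centered on $\partial\Omega$. So $\Omega$ is $C\delta_0$-Reifenberg flat. If $\delta_j\to0$, the same lemma shows that the flatness tends to $0$ uniformly with the radius. In that case $\omega$ is asymptotically optimally doubling by [KT2, Theorem 3.4].

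Let $K=\partial\Omega\cap\partial D$. Flatness with $a\ge1$ gives $\sup_{B(Q,r)}w\ge r/2$. Since $w\le\mu_0G_D$, we have $K\subset K_*$ with $c_*=1/(2\mu_0)$. Proposition 6.1 gives the required bound on $\dim K$ or $\mathcal H^h(K)$. It also gives $\sigma(K)=0$ and $\omega_\Omega(K)\le\omega_D(K)=0$.

Off $K$, the set $\partial\Omega$ is the flat free boundary of a local minimizer. By [AC, §8] it is real analytic there, and $|\nabla w|=1$ on it. Hence $S\subset K$ and $\sigma=\mu_0\,\omega_\Omega$.

Suppose that $\partial\Omega$ were Ahlfors regular. Then $\nabla w$ would be bounded, by (2.2). For a dimensional $C$, the bounded subharmonic function $|\nabla w|-1-Cw$ in $\Omega\setminus\overline B(0,1/2)$ would be nonpositive on the boundary, except on the null set $K$. So $|\nabla w|\le1+Cw$. But on $|X|=1-\delta_0$, (7.1) and interior estimates give $w\le C\delta_0$ and $|\nabla w|\ge2-C\delta_0$. This is a contradiction. By Theorem 3.1, $S\ne\emptyset$.

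Finally, the Gauss–Green formula gives $|\int_{\Delta(Q,r)}\vec n\,d\sigma|\le Cr^n$. If $\vec n$ were in VMO, its averages on small balls would have length at least $1/2$, and $\partial\Omega$ would be Ahlfors regular. So $\vec n\notin\mathrm{VMO}$. Taking $\delta_0=\delta/C$ finishes the proof. □
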